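# The dichotomy conjecture for restriction algebras holds exactly for discrete groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The dichotomy conjecture asserts that every closed subset of a locally compact abelian group is either a Helson set or a set of analyticity. We disprove it in every non-discrete group, including the circle, by constructing a compact non-Helson set on whose restriction algebra all $C^2$ functions operate. We prove it in every discrete group, including the integers.

## 1. Introduction

Let $\Gamma$ be a locally compact abelian group with dual $G$. Let $A(\Gamma)$ and $B(\Gamma)$ be the algebras of Fourier transforms of $L^1(G)$ and $M(G)$. For closed $E\subset\Gamma$, let $A(E)$ and $B(E)$ be their restrictions to $E$, with the quotient norms. These coincide when $E$ is compact.

The set $E$ is a *Helson set* if $A(E)=C_0(E)$. In a discrete group it is then called a *Sidon set*. A function $F:[-1,1]\to\mathbb C$ *operates* on $A(E)$ if $F\circ f\in A(E)$ for every $f\in A(E)$ with values in $[-1,1]$. The set $E$ is a *set of analyticity* if every operating function is real-analytic near $0$. Put
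$$N_E(t)=\sup\{\|e^{if}\|_{B(E)}: f\in B(E)\text{ real},\ \|f\|_{B(E)}\le t\}.$$

The **dichotomy conjecture**, which dates from the 1960s, says that every closed set is a Helson set or a set of analyticity [4, 8, 10].

### Previous results

- Helson, Kahane, Katznelson and Rudin [6] proved that every infinite $\Gamma$ is itself a set of analyticity.
- Katznelson [9] proved that a compact set is Helson if $|x|^{1/2}$ operates.
- Kahane and Katznelson [7] and Varopoulos [15] proved analyticity for sets with enough arithmetic structure, such as sets containing large sumsets.
- Katznelson and Malliavin [10] and Kahane and Katznelson [8] verified the conjecture for classes of random sets. The paper [8] lists the case $\Gamma=\mathbb Z$ as a long-standing open problem.
- Bourgain [1] proved the dichotomy for restrictions of two-fold tensor algebras over discrete spaces. Bourgain and Milman [2] proved a related dichotomy for cotype.
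- Zafran [16] disproved the analogous conjecture for homogeneous Banach algebras.

To my knowledge, the conjecture was open both for $\mathbb T$ and for $\mathbb Z$. We decide it for every group.

### New results

**Theorem 1.** *Every non-discrete locally compact abelian group contains a compact non-Helson set $E$ with $N_E(t)\le C(1+t)$ for all $t\ge0$. Every $F\in C^2[-1,1]$ operates on $A(E)$, so $E$ is not a set of analyticity.*

Linear growth is the least possible for a compact non-Helson set (Proposition 2.4).

**Theorem 2.** *If $E$ is a non-Sidon subset of a discrete abelian group, then $N_E(t)\ge e^{t/2000}$ for all $t\ge0$, and $E$ is a set of analyticity.*

### Method

The starting point is Flores's proof [3] that convolution on $\ell^1(\mathbb Z)$ is not open. To examine a statement that is uniform in a frequency $n$, he takes limits of Fourier coefficients in the ultrapower $\mathbb Z^{\mathcal U}$. There $[n]$ is independent of $\mathbb Z$ and becomes a new circle variable. (A related limiting device appears in [11].)

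We use this idea in Lemma 2.2, the core of Theorem 1. Flores reads a winding number from the new variable. We read a drop in rank, which pays for a gain in relative entropy. The invariant that we preserve is modelled on "information causality" [12].

For Theorem 2, the new independent variables are Haar-random translations. We control them by conditioning on Gaussian observations, in the spirit of Eldan's stochastic localization and of the wringing method of Dueck and Ahlswede.

### Conventions

Haar measure on a compact group has mass one, and "polynomial" means trigonometric polynomial. Standard facts about Fourier algebras are in [14]. In particular, a compact set $E$ is Helson if and only if $\|\sigma\|\le C\|\hat\sigma\|_\infty$ for all measures $\sigma$ on $E$.

We write $D(\cdot\|\cdot)$ for relative entropy and $I(\cdot\,;\cdot)$ for mutual information, with natural logarithms. We use the chain rule, data processing, and the inequalities
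$$\tfrac12\|p-q\|_1^2\le D(p\|q)\le\int\frac{(p-q)^2}{q}.$$
The first of these is Pinsker's inequality. Sections 2 and 3 are independent and have separate notation.

## 2. The counterexample

We first work on a compact metrizable abelian group $K$ with dual $X$, in one of two cases:

1. $R=\mathbb Z$, and $X$ has unbounded exponent.
2. $R$ is a finite prime field, and $K=R^{\mathbb N}$.

Fix characters $\chi_n\in X$ such that, for each nonzero $j\in R$, the sequence $j\chi_n$ eventually leaves every finite set. In case 2, any distinct characters work. In case 1, let finite symmetric sets $F_n$ increase to $X$. Since $n!X$ is infinite, we can choose $\chi_n$ with $n!\chi_n\notin\bigcup_{1\le j\le n}(n!/j)F_n$. For $K=\mathbb T$, one can take $\chi_n(y)=y^n$.

Let $\mathbb S=\hat R\subset\mathbb T$ and $\lambda=\int_{\mathbb S}(\operatorname{Re}z)^2dz\in\{\frac12,1\}$. For every polynomial $\Phi$ on $K\times\mathbb S$,
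$$\int_K\Phi(y,\chi_n(y))\,dy=\int_K\int_{\mathbb S}\Phi(y,z)\,dz\,dy\quad\text{for all large }n.\tag{2.1}$$

### 2.1. Tests

A *test* $\tau=(m,W,\pi,\rho)$ consists of:

- an integer $m\ge1$ and a subgroup $W\le R^m$;
- a homomorphism $\pi:W\to X$;
- a probability density $\rho$ on $\hat W$ with spectrum in $W\cap\{0,\pm1\}^m$.

On input $y\in K$, the test outputs $\pi^*y+Z\in\hat W$. Here $\pi^*$ is the dual homomorphism and $Z$ is independent noise with density $\rho$. If the input has density $p$, the output has density
$$p^\tau=\sum_{v\in W}\hat\rho(v)\,\hat p(\pi v)\,v.\tag{2.2}$$

The *cost* of the test is $c(\tau)=m+\operatorname{rank}_R W$. Running two tests on the same input with independent noises is again a test, and the costs add.

The *elementary test* of $\chi\in X$ has $m=1$, $W=R$, $\pi(1)=\chi$ and $\rho(z)=1+\operatorname{Re}z$. Its cost is $2$. Its output lies in $\mathbb S$ and has mean $\lambda\chi(y)$.

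Call $(p,q)$ a *pair* if $p$ and $q$ are strictly positive polynomial probability densities on $K$ with $q/2\le p\le 3q/2$. Then $D(p^\tau\|q^\tau)\le\log(3/2)<1$ for every test. Define
$$\kappa(p,q)=\sup_\tau\frac{D(p^\tau\|q^\tau)}{c(\tau)}.$$

Let $\mathcal B\subset C(K)$ be the uniformly closed convex hull of the functions
$$y\longmapsto\frac{\mathbb E\,\phi(\text{output of }\tau\text{ on input }y)}{4\sqrt{c(\tau)+1}},$$
where $\tau$ is a test and $\phi$ is a continuous complex function with $|\phi|\le1$. The set $\mathcal B$ is balanced and closed under conjugation. Its elements have modulus at most $1/4$.

**Lemma 2.1.** *If $t\ge1$ and $f$ is a real polynomial with $\|f\|_{A(K)}\le t$, then $\cos f$ and $\sin f$ lie in $60t\,\mathcal B$.*

*Proof.* We use the Poisson product estimator from Monte Carlo theory. Write $f/t=\mathbb E\operatorname{Re}(\alpha\psi)$, with a random character $\psi$ and a random scalar $|\alpha|\le1$. Take independent copies $(\alpha_j,\psi_j)$ and an independent Poisson variable $N$ of mean $t^2$. Then
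$$e^{if}=\mathbb E\prod_{j=1}^N\Big(1+\frac it\operatorname{Re}(\alpha_j\psi_j)\Big).$$

Fix $N$ and the $(\alpha_j,\psi_j)$, and let $\zeta_j$ be the outputs of independent elementary tests of the $\psi_j$. The product above is the mean of $\prod_j(1+i\operatorname{Re}(\alpha_j\zeta_j)/(\lambda t))$. It therefore lies in
$$4\sqrt{2N+2}\,(1+4/t^2)^{N/2}\,\mathcal B.$$
For $N=0$, use the test with $m=1$ and $W=0$.

By Cauchy–Schwarz, this scalar factor has expectation at most $4\sqrt{2t^2+2}\,e^2<60t$. Hence $e^{if}\in60t\,\mathcal B$. Take real and imaginary parts. ∎

### 2.2. Adding a high frequency

**Lemma 2.2.** *Let $(p,q)$ be a pair with $\kappa(p,q)<\kappa_0\le1$. Let $b$ be a real polynomial whose uniform distance from $\mathcal B$ is less than $\sqrt{\kappa_0}/8$. Put*
$$p_n=p\,(1+b\operatorname{Re}\chi_n),\qquad q_n=q\,(1+b\operatorname{Re}\chi_n).$$
*Then, for all large $n$, $(p_n,q_n)$ is a pair and $\kappa(p_n,q_n)<\kappa_0$.*

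*Proof.* Since $|b|\le1/2$, (2.1) shows that $(p_n,q_n)$ is eventually a pair. Choose $0<\kappa<\kappa'<\kappa_0$ with $\kappa(p,q)\le\kappa$ and $\operatorname{dist}(b,\mathcal B)<\sqrt\kappa/8$.

Suppose the conclusion fails. Along a subsequence there are then tests $\tau_n=(m_n,W_n,\pi_n,\rho_n)$ with
$$D(p_n^{\tau_n}\|q_n^{\tau_n})\ge\kappa'c(\tau_n).$$
Their costs are at most $1/\kappa'$. Replace $W_n$ by the subgroup generated by $W_n\cap\{0,\pm1\}^{m_n}$. This preserves the relative entropy and does not increase the cost. Only finitely many $(m_n,W_n)$ now occur. Passing to a further subsequence, we may assume that $m_n=m$, $W_n=W$, and $\rho_n\to\rho$ uniformly. Write $c$ for the common cost.

*Step 1: pass to the ultrapower.* Let $\mathcal U$ be a nonprincipal ultrafilter on the remaining indices. Put
$$\pi=[\pi_n]:W\to X^{\mathcal U},\qquad \nu=[\chi_n]\in X^{\mathcal U}.$$
By the choice of $\chi_n$, we have $j\nu\notin X$ for every nonzero $j\in R$. Define
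$$W'=\pi^{-1}(X\oplus R\nu),\qquad W^0=\pi^{-1}(X).$$
On $W'$ write $\pi v=\pi'v+k(v)\nu$, with homomorphisms $\pi':W'\to X$ and $k:W'\to R$. Then $W^0=\ker k$.

Since $p$ and $bp$ have finite spectra, $\lim_{\mathcal U}\hat p_n(\pi_nv)=0$ for $v\notin W'$. For $v\in W'$,
$$\lim_{\mathcal U}\hat p_n(\pi_nv)=\hat p(\pi'v)1_{k(v)=0}+\tfrac12\widehat{bp}(\pi'v)\big(1_{k(v)=1}+1_{k(v)=-1}\big).\tag{2.3}$$
The same holds for $q$.

By (2.2), the output densities converge uniformly along $\mathcal U$ to densities $\bar p,\bar q$. These have spectrum in $W'$, so we regard them as densities on $\hat W'$. The function $s\log(s/t)$ is continuous on the cone $t/2\le s\le3t/2$. Therefore
$$D(\bar p\|\bar q)\ge\kappa'c.\tag{2.4}$$

Let $\tau'$ and $\tau^0$ be the tests on $K$ with groups $W',W^0\le R^m$, homomorphism $\pi'$, and the corresponding marginals of $\rho$. Both cost at most $c$. Put $D_0=D(p^{\tau^0}\|q^{\tau^0})$.

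If $k$ omits the value $1$, then (2.3) gives $D(\bar p\|\bar q)=D_0\le\kappa c$, contradicting (2.4). So there is $v_1$ with $k(v_1)=1$, and $W'=W^0\oplus Rv_1$. The rank drops, so $c(\tau^0)\le c-1$. Hence
$$\Sigma:=\kappa c-D_0\ge\kappa.\tag{2.5}$$

*Step 2: the entropy carried by the new variable.* Identify $\hat W'$ with $\hat W^0\times\mathbb S$. The output of $\tau'$ is then $(u,\zeta)$, where $u$ is the output of $\tau^0$. For $g\in C(K)$, put
$$\beta_p^g(u)=\mathbb E_p[g(y)\bar\zeta\mid u],\qquad [g]=\|\beta_p^g-\beta_q^g\|_{L^2(p^{\tau^0})}.$$
The subscript indicates the density of the input $y$. The map $g\mapsto[g]$ is a seminorm, and $[g]\le2\|g\|_\infty$.

We have
$$\sum_{k(v)=1}\hat\rho(v)\widehat{bp}(\pi'v)\,v(u,z)=z\,p^{\tau^0}(u)\,\beta_p^b(u).$$
Thus (2.3) says that
$$\bar p(u,z)=p^{\tau^0}(u)\big(1+\operatorname{Re}(z\beta_p^b(u))\big),$$
and likewise for $q$. Since $|\beta_q^b|\le1/2$, the chain rule and the upper bound for relative entropy give
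$$D(\bar p\|\bar q)\le D_0+2[b]^2.\tag{2.6}$$

*Step 3: estimate $[b]$.* Let $g(y)$ be the mean of $\phi(w)$, where $w$ is the output of a test $\sigma$ and $|\phi|\le1$. Run $\tau'$ and $\sigma$ together. Then $\beta_p^g(u)=\mathbb E_p[\phi(w)\bar\zeta\mid u]$, and likewise for $q$.

The relative entropy of the joint output $(u,\zeta,w)$ is at most $\kappa(c+c(\sigma))$. Apply Pinsker's inequality conditionally on $u$, then the chain rule and (2.5):
$$[g]^2\le2\big(\kappa(c+c(\sigma))-D_0\big)\le2(c(\sigma)+1)\Sigma.$$
Hence the seminorm is at most $\sqrt{\Sigma/8}$ on $\mathcal B$, and
$$[b]\le\sqrt{\Sigma/8}+\sqrt\kappa/4\le\sqrt{\Sigma/2}.$$
Now (2.6) gives $D(\bar p\|\bar q)\le D_0+\Sigma=\kappa c$, contradicting (2.4). ∎

**Lemma 2.3.** *Let $q$ be a strictly positive polynomial probability density, and let $\kappa_0>0$. There is a real polynomial $h$ with*
$$|h|\le\tfrac12,\qquad\int hq=0,\qquad\int h^2q\ge\tfrac1{100},\qquad\kappa((1+h)q,q)<\kappa_0.$$

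*Proof.* Form the Rudin–Shapiro polynomials
$$P_0=Q_0=1,\qquad P_{j+1}=P_j+\psi_jQ_j,\qquad Q_{j+1}=P_j-\psi_jQ_j,$$
choosing characters $\psi_j$ so that the two summands have disjoint spectra. All coefficients lie in $\{0,\pm1\}$, and $|P_j|^2+|Q_j|^2=2^{j+1}$.

Among the real and imaginary parts of $2^{-(j+1)/2}P_j$ and $2^{-(j+1)/2}Q_j$, one function $h'$ therefore satisfies $|h'|\le1$ and $\int h'^2q\ge1/4$. Put $h=(h'-\int h'q)/4$. As $j\to\infty$, both $\int h'q$ and $\|\widehat{hq}\|_\infty$ tend to zero. This gives the first three properties for large $j$.

For $p=(1+h)q$ and any test, (2.2) gives
$$D(p^\tau\|q^\tau)\le\int\frac{(p^\tau-q^\tau)^2}{q^\tau}\le\|p^\tau-q^\tau\|_1\le3^m\|\widehat{hq}\|_\infty.$$
So $\kappa(p,q)\le\sup_{m\ge1}m^{-1}\min(1,3^m\|\widehat{hq}\|_\infty)$, which tends to zero. ∎

### 2.3. Construction of the set

Enumerate as $g_1,g_2,\dots$ the functions $\cos f/(60t)$ and $\sin f/(60t)$, where $t\ge1$ is rational and $f$ is a real polynomial with coefficients in $\mathbb Q+i\mathbb Q$ and $\|f\|_{A(K)}\le t$. By Lemma 2.1, each $g_i$ lies in $\mathcal B$.

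Put $\kappa_\ell=4^{-\ell}$ and $\eta_\ell=\sqrt{\kappa_\ell}/20$. Choose integers $L_\ell$ with
$$\frac{144}{L_\ell\,\eta_{\ell+1}^2}\le\frac{2^{-\ell}}{100\,\ell}.$$

We build a generalized Riesz product. Start with $q=1$. Each modification multiplies the current density $q$ by a factor $1+b\operatorname{Re}\chi_n$. At any moment, finitely many integrals of polynomials against $q$ have been declared *frozen*. We always take $n$ so large that these do not change, which is possible by (2.1).

**Stage $\ell$.** Freeze the Fourier coefficient of $q$ at the $\ell$-th element of $X$. Choose $h_\ell$ by Lemma 2.3 with $\kappa_0=\kappa_\ell$, and freeze $\int h_\ell^2q$. We maintain the following invariant:
$$((1+h_j)q,q)\text{ is a pair and }\kappa((1+h_j)q,q)<\kappa_j\qquad(j\le\ell).\tag{2.7}$$

Set $r_{\ell,\ell}=g_\ell$. For $i<\ell$, the previous stage supplies a continuous real function $r_{i,\ell}$ with $|r_{i,\ell}|\le\eta_\ell$. For $i=1,\dots,\ell$ in turn, do the following.

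1. Choose a real polynomial $b=b_{i,\ell}$ with $\|b-r_{i,\ell}\|_\infty\le\eta_{\ell+1}/4$. Then $\operatorname{dist}(b,\mathcal B)\le2\eta_\ell<\sqrt{\kappa_j}/8$ for all $j\le\ell$.

2. Multiply $q$ successively by $L_\ell$ factors $1+b\operatorname{Re}\psi_s$, each $\psi_s$ being a sufficiently late $\chi_n$. Lemma 2.2 preserves (2.7). Put $Z_s=\lambda^{-1}\operatorname{Re}\psi_s-b$. Since
$$\int_{\mathbb S}(\lambda^{-1}\operatorname{Re}z-b)(1+b\operatorname{Re}z)\,dz=0,$$
(2.1) also lets us arrange that $\int Z_{s'}Z_s\,q=0$ for all $s'<s$, just after the $s$-th factor is inserted. Freeze these integrals.

3. Put $a_{i,\ell}=(\lambda L_\ell)^{-1}\sum_s\operatorname{Re}\psi_s$, so that $\|a_{i,\ell}\|_{A(K)}\le2$. Let $r_{i,\ell+1}$ be $2(r_{i,\ell}-a_{i,\ell})$ truncated to the interval $[-\eta_{\ell+1},\eta_{\ell+1}]$.

Every Fourier coefficient is eventually frozen, so the densities converge weak-* to a probability measure $\mu$. Define the compact set
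$$E=\bigcap_{i\le\ell}\{y\in K:|r_{i,\ell}(y)-a_{i,\ell}(y)|\le\eta_{\ell+1}/2\}.$$

Within each block, the $Z_s$ are orthogonal in $L^2(\mu)$ and bounded by $3$. Thus $\int(a_{i,\ell}-b_{i,\ell})^2d\mu\le9/L_\ell$. Chebyshev's inequality and the choice of $L_\ell$ give
$$\mu(K\setminus E)\le1/100.$$

### 2.4. Proof of Theorem 1

**Growth of exponentials.** On $E$ no truncation occurs, so $r_{i,\ell}=a_{i,\ell}+r_{i,\ell+1}/2$. Hence
$$g_i=\sum_{\ell\ge i}2^{i-\ell}a_{i,\ell}\quad\text{on }E,$$
and $\|g_i\|_{A(E)}\le4$. Every real $f\in A(E)$ has a real extension to $K$ of almost the same norm. Approximating that extension in $A(K)$ by rational polynomials gives
$$N_E(t)\le480\,t\qquad(t\ge1).$$

**The set is not Helson.** Apply Pinsker's inequality to an elementary test in (2.7), and pass to the limit. This gives $\|\widehat{h_\ell\mu}\|_\infty\le4\sqrt{\kappa_\ell}$. For a Borel set $S$ and any polynomial $P$, it follows that
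$$\|\widehat{1_Sh_\ell\mu}\|_\infty\le4\sqrt{\kappa_\ell}\,\|P\|_{A(K)}+\|1_S-P\|_{L^1(\mu)}.$$
Polynomials are dense in $L^1(\mu)$, so
$$\|\widehat{1_Sh_\ell\mu}\|_\infty\to0\qquad(\ell\to\infty).\tag{2.8}$$
On the other hand,
$$\|1_Eh_\ell\mu\|\ge2\int_Eh_\ell^2\,d\mu\ge2\Big(\frac1{100}-\frac1{400}\Big)>\frac1{100}.$$
Thus $E$ is not a Helson set.

**General groups.** By the structure theorem, a non-discrete $\Gamma$ contains a closed copy of $\mathbb R$ or an infinite compact subgroup. The algebra $A(E)$ is the same whether it is computed in $\Gamma$ or in a closed subgroup containing $E$ [14, §2.7].

Every infinite abelian group has a countably infinite quotient: embed a countably infinite subgroup in a countable divisible group, and extend the embedding. If this quotient has bounded exponent, it is a direct sum of cyclic groups, so it maps onto an infinite vector space over a finite prime field. By duality, every infinite compact abelian group contains a group $K$ of one of our two types.

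For $\mathbb R$, take the set $E\subset\mathbb T$ constructed above. For some closed half-circle $J$, we have $\|1_{E\cap J}h_\ell\mu\|\ge1/200$ for infinitely many $\ell$. By (2.8), $E\cap J$ is not Helson, and it inherits the linear bound. By Wiener's local isomorphism [14, §2.7], its restriction algebras in $\mathbb T$ and in $\mathbb R$ coincide, with equivalent norms.

**Operating functions.** Extend $F\in C^2[-1,1]$ to a $2\pi$-periodic $C^2$ function. By Cauchy–Schwarz, $\sum_n(1+|n|)|\hat F(n)|<\infty$. So $F\circ f=\sum_n\hat F(n)e^{inf}$ converges in $A(E)$. ∎

The following amplification argument, in the spirit of [9], shows that the growth rate is optimal.

**Proposition 2.4.** *If $E$ is compact and $N_E(t)\le2t/\pi$ for some $t>0$, then $E$ is Helson.*

*Proof.* The map $f\mapsto\frac\pi2\sin f$ preserves the real ball of radius $t$ in $A(E)$. If $f$ is real and $\|f\|\le\min(1,t)$, its iterates converge pointwise and boundedly to $\frac\pi2\operatorname{sign}f$. By scaling,
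$$\Big|\int\operatorname{sign}f\,d\sigma\Big|\le\frac{2t}{\pi}\|\hat\sigma\|_\infty$$
for every real $f\in A(E)$ and every measure $\sigma$ on $E$. Such an $f$ can equal $1$ and $-1$ on any two disjoint compact sets. Regularity of $\sigma$ now gives $\|\sigma\|\le\frac{4t}\pi\|\hat\sigma\|_\infty$. ∎

## 3. Discrete groups

Now $\Gamma$ is discrete, $G$ is compact, and $E\subset\Gamma$ is not Sidon. Deleting finitely many points leaves a non-Sidon set, so assume $0\notin E$. We use two published results.

**Pisier's entropy criterion [13].** Suppose there is $\alpha>0$ such that, for every finite $S\subset E$, there are at least $2^{\alpha|S|}$ points of $G$ at mutual distance at least $\alpha$ in the pseudometric $\max_{\gamma\in S}|\gamma(x)-\gamma(y)|$. Then $E$ is Sidon.

**The I–MMSE formula [5].** Write $\operatorname{mmse}(\zeta\mid Y)=\mathbb E|\zeta-\mathbb E[\zeta\mid Y]|^2$. Let $\zeta$ be a bounded random vector, and let $W$ be a standard Brownian motion independent of $(\zeta,Y)$. Then
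$$I(\zeta;t\zeta+W_t\mid Y)=\frac12\int_0^t\operatorname{mmse}(\zeta\mid Y,\,r\zeta+W_r)\,dr.\tag{3.1}$$

### 3.1. A critical finite subset

Let $S\subset E$ be finite, with $d=|S|$. Put $\xi(x)=(\gamma(x))_{\gamma\in S}\in\mathbb C^S$. We regard $\mathbb C^S$ as $\mathbb R^{2d}$, with $\langle u,v\rangle=\operatorname{Re}\sum u_\gamma\bar v_\gamma$. Products of vectors are coordinatewise.

For Haar-distributed $x$, the vector $\xi=\xi(x)$ satisfies $|\xi|^2=d$, $\mathbb E\xi=0$ and $\operatorname{Cov}\xi\le\mathrm{Id}$. Consider the observation $U_s=s\xi+W_s$. Then $\mathbb E[\xi\mid U_s]=m(U_s)$, where
$$m(u)=\frac{\int\xi(x)e^{\langle u,\xi(x)\rangle}dx}{\int e^{\langle u,\xi(x)\rangle}dx}.$$
The derivative $\nabla m(U_s)$ is the conditional covariance matrix of $\xi$.

Under any prior, two observations of durations $s$ and $r$ with independent noises have their sum as a sufficient statistic. This sum is an observation of duration $s+r$. In particular,
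$$\eta_\gamma(s)=\mathbb E|m_\gamma(U_s)|^2\in[0,1]$$
is nondecreasing in $s$.

Translation invariance gives $m(\xi(x)u)=\xi(x)m(u)$. The noise is invariant under coordinatewise rotations, so $\mathbb E[m_\gamma(U_s)\mid x]$ is a constant multiple of $\gamma(x)$. Pairing with $\overline{\gamma(x)}$ identifies the constant:
$$\mathbb E[m_\gamma(U_s)\mid x]=\eta_\gamma(s)\gamma(x).\tag{3.2}$$

**Lemma 3.1.** *For $0<\delta\le1/64$, there is a nonempty finite $S\subset E$ with*
$$I(x;U_{8\delta})\le2\delta d,\qquad \eta_\gamma(8\delta)\ge\tfrac12\ \ (\gamma\in S),\qquad\sum_{\gamma\in S}(1-\eta_\gamma(\delta))\ge d/8.$$

*Proof.* Write $I_S=I(x;U_{8\delta})$. By Pisier's criterion, for some nonempty $S$ the group has a $\delta$-net of fewer than $2^{\delta|S|}$ points. Let $Y$ be a net point nearest to $x$. Its entropy is at most $\delta|S|$, so (3.1) gives
$$I_S\le\delta|S|+I(x;U_{8\delta}\mid Y)\le(\delta+4\delta^3)|S|\le2\delta|S|.$$

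Now choose an inclusion-minimal nonempty $S$ with $I_S\le2\delta|S|$. Then $I_{S\setminus\{\gamma\}}\ge2\delta(d-1)$ for each $\gamma\in S$. The chain rule and (3.1), applied to the coordinate $\gamma$, give
$$2\delta\ge I_S-I_{S\setminus\{\gamma\}}\ge4\delta(1-\eta_\gamma(8\delta)).$$
This is the second assertion.

If $d=1$, then $m(0)=0$ and $\|\nabla m\|\le1$. This would give $\eta_\gamma(s)\le s^2+2s<1/2$ at $s=8\delta$. Hence $d\ge2$, and
$$\delta d\le2\delta(d-1)\le I_S\le\frac{\delta d}2+4\delta\sum_\gamma(1-\eta_\gamma(\delta)).$$
This is the third assertion. ∎

Fix such an $S$, and define
$$w_\gamma=\frac2\delta\int_{\delta/2}^{\delta}(1-\eta_\gamma(s))^2ds,\qquad P=\frac1d\sum_{\gamma\in S}w_\gamma\gamma,\qquad Q=\frac1d\sum_{\gamma\in S}w_\gamma\eta_\gamma(8\delta)\gamma.$$
The coefficients of $Q$ are nonnegative. Lemma 3.1 and Cauchy–Schwarz give
$$Q(0)\ge2^{-7}.\tag{3.3}$$

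### 3.2. An exponential inequality

For real $H\in C(G)$, write $\mathcal L(H)=\log\int_Ge^H$.

**Proposition 3.2.** *For each $\omega\in\mathbb T$, there is a real $V\in A(G)$ with $\int V=0$ and $\|V\|_{A(G)}\le2\delta^3d$ such that*
$$H=\tfrac13\big(\delta^2d\operatorname{Re}(\omega P)-V\big)\quad\text{satisfies}\quad 3\mathcal L(H)\le13\,\delta^4d.$$

*Proof.* Let $\rho$ be a positive continuous probability density on $G$, and put $D=\int\rho\log\rho$. We construct $V$, independent of $\rho$, such that
$$\delta^2d\int\operatorname{Re}(\omega P)\rho\le3D+13\delta^4d+\int V\rho.\tag{3.4}$$
Taking $\rho=e^{H-\mathcal L(H)}$ then proves the proposition.

Let $x_2$ be Haar-distributed, and let $x_1-x_2$ be independent of $x_2$ with density $\rho$. Then $x_1$ is also Haar-distributed, and $I(x_1;x_2)=D$. Put $\xi_1=\omega\xi(x_1)$ and $\xi_2=\xi(x_2)$.

Let $W^1,W^2,B$ be Brownian motions, independent of each other and of $(x_1,x_2)$. For $s\in[\delta/2,\delta]$ and $r\in[0,\delta^2]$, define
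$$O_i=s\xi_i+W_s^i,\qquad O=(O_1,O_2),\qquad Y_r=r(\xi_1+\xi_2)+B_r,\qquad Y_r^i=r\xi_i+B_r.$$
For $\{i,j\}=\{1,2\}$, put
$$a_i=\mathbb E[\xi_i\mid O_i],\qquad b_i=\mathbb E[\xi_i\mid O_i,Y_r^i],\qquad c_i=\mathbb E[\xi_i\mid O_i,Y_r^i,x_j]=\mathbb E[\xi_i\mid O,Y_r,x_j].$$
The last equality holds because the two conditionings differ only by the independent variable $W_s^j$.

Below, $\|\cdot\|$ is the $L^2$ norm, and $\operatorname{Av}$ is the uniform average over $(s,r)$.

*Step 1: an information inequality.* Data processing gives
$$I(x_1;x_2\mid O)\le I(x_1,O_1;x_2,O_2)=D.$$
With $Y=Y_{\delta^2}$, the chain rule therefore gives
$$\begin{aligned}I(x_1,x_2;Y\mid O)&=I(x_1;Y\mid O)+I(x_2;Y\mid O,x_1)\\&\le D+I(x_1;Y\mid O,x_2)+I(x_2;Y\mid O,x_1).\end{aligned}\tag{3.5}$$

By orthogonality,
$$\operatorname{mmse}(\xi_i\mid O,Y_r,x_j)=\|\xi_i-a_i\|^2-\|c_i-a_i\|^2.$$
The vectors $\sum_i(\xi_i-a_i)$ and $\sum_i(c_i-a_i)$ have the same conditional expectation given $(O,Y_r)$. Hence
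$$\operatorname{mmse}(\xi_1+\xi_2\mid O,Y_r)\ge\Big\|\sum_i(\xi_i-a_i)\Big\|^2-\Big\|\sum_i(c_i-a_i)\Big\|^2.$$
Insert these into (3.5), using (3.1). The squared terms cancel, leaving
$$\delta^2\,\mathbb E\langle\xi_1-a_1,\xi_2-a_2\rangle\le D+\int_0^{\delta^2}\mathbb E\langle c_1-a_1,c_2-a_2\rangle\,dr.$$

Given $(x_1,x_2)$, the vectors $a_1,a_2$ are independent. Use (3.2) and average over $s$:
$$\delta^2d\int\operatorname{Re}(\omega P)\rho\le D+\delta^2\operatorname{Av}\mathbb E\langle c_1-a_1,c_2-a_2\rangle.\tag{3.6}$$

*Step 2: remove the dependence on $\rho$.* Write $c_i-a_i=\Delta_i+e_i$, where $\Delta_i=b_i-a_i$ and $e_i=c_i-b_i$.

We have $\|\Delta_i\|^2=\sum_\gamma(\eta_\gamma(s+r)-\eta_\gamma(s))$. Its integral in $s$ is at most $rd$, so
$$\operatorname{Av}\|\Delta_i\|^2\le2\delta d.\tag{3.7}$$

Next, $\|e_i\|^2$ is the decrease in mmse caused by revealing $x_j$, given an observation $U_{s+r}$ of $x_i$. By (3.1), the integral of this decrease over durations in $[0,T]$ is
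$$2\big(I(x_i;U_T)-I(x_i;U_T\mid x_j)\big)=2I(x_j;U_T)\le2D.$$
Thus $\operatorname{Av}\|e_i\|^2\le4D/\delta$.

By Cauchy–Schwarz, the terms of (3.6) that involve some $e_i$ contribute at most
$$2\sqrt{8\delta^4dD}+4\delta D\le8\delta^4d+2D.$$
Consequently,
$$\delta^2d\int\operatorname{Re}(\omega P)\rho\le3D+8\delta^4d+\delta^2\operatorname{Av}\mathbb E\langle\Delta_1,\Delta_2\rangle.\tag{3.8}$$

*Step 3: the remaining term is a matrix coefficient.* Fix $s$ and $r$. The torus $\mathbb T^S$ acts unitarily on $L^2(\operatorname{law}(B_r);\mathbb C^S)$ by $(\Pi(z)\Theta)(v)=z\Theta(\bar zv)$. With $\mathbf 1=(1,\dots,1)$, take
$$\Theta(v)=\mathbb E\big[m((s+r)\mathbf 1+W_s+v)-m(s\mathbf 1+W_s)\big].$$
Equivariance of $m$ gives
$$\mathbb E[\Delta_i\mid x_1,x_2,B_r]=(\Pi(\xi_i)\Theta)(B_r).$$
In particular, $\|\Theta\|\le\|\Delta_i\|$.

The vectors $\Delta_1,\Delta_2$ are independent given $(x_1,x_2,B_r)$. Therefore
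$$\mathbb E\langle\Delta_1,\Delta_2\rangle=\int V_{s,r}\,\rho,\qquad V_{s,r}(x)=\operatorname{Re}\big(\Pi(\omega\xi(x))\Theta,\Theta\big)_{L^2}.$$
This function does not depend on $\rho$. Decomposing $\Pi$ into characters shows that $\|V_{s,r}\|_{A(G)}\le\|\Theta\|^2$. By (3.7), the function $V_0=\delta^2\operatorname{Av}V_{s,r}$ has $A(G)$-norm at most $2\delta^3d$.

*Step 4: its mean is small.* Let $\Theta_0=\int_G\Pi(\xi(x))\Theta\,dx$. This averaging is an orthogonal projection that commutes with $\Pi$. So $|\int V_{s,r}|\le\|\Theta_0\|^2$.

Put $\tau=s+r$ and $g(w)=\int_Gm(\tau\xi(x)+w)\,dx$. Since $\mathbb Ea_2=0$,
$$\Theta_0(B_r)=\mathbb E[g(W_s+B_r)\mid B_r].$$
Expand $g=\sum_jg_j$ into Hermite components for the Gaussian law of variance $\tau$. Then $g_0=0$, $\sum_j\|g_j\|^2\le d$, and
$$\|\Theta_0\|^2=\sum_{j\ge1}(r/\tau)^j\|g_j\|^2.$$

Gaussian integration by parts gives $g_1(w)=Cw$, where $C=\mathbb E\operatorname{Cov}(\xi\mid U_\tau)$. We have $0\le C\le\operatorname{Cov}\xi\le\mathrm{Id}$ and $\operatorname{tr}C\le d$. Hence $\|g_1\|^2=\tau\operatorname{tr}C^2\le\tau d$. It follows that
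$$\|\Theta_0\|^2\le rd+(r/\tau)^2d\le5\delta^2d.$$

Thus $|\int V_0|\le5\delta^4d$. With $V=V_0-\int V_0$, inequality (3.8) gives (3.4). ∎

### 3.3. Exponential growth

Let $N_E^*(t)$ be the supremum of $\|e^{if}\|_{A(S)}$ over finite $S\subset E$ and real $f\in B(\Gamma)$ with $\|f\|\le t$. This function is nondecreasing, is at most $N_E(t)$, and satisfies $N_E^*(t+t')\le N_E^*(t)N_E^*(t')$.

Fix $n\ge1$. Put $k=2^{24}$ and $\delta=2^{-8n}$, so that $k^n=\delta^{-3}$. Take $S,P,Q$ as above. Choose independent Haar points $x_{jl}\in G$ for $1\le j\le n$ and $1\le l\le k$. Define
$$T_j\Phi=\sum_{l=1}^k\Phi(\cdot+x_{jl}),\qquad T=T_1\cdots T_n.$$
The operator $T$ multiplies a character $\gamma$ by $h(\gamma)=\prod_jh_j(\gamma)$, where $h_j(\gamma)=\sum_l\gamma(x_{jl})$.

**An upper bound for $TQ$.** Take $H,V$ from Proposition 3.2. Independence and Jensen's inequality give $\mathbb E\mathcal L(T_j\Phi)\le k\mathcal L(\Phi)$ for every fixed real $\Phi\in C(G)$. Iterating,
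$$3\,\mathbb E\mathcal L(TH)\le13k^n\delta^4d=13\delta d.$$
For $\gamma\ne0$ we have $\mathbb E|h(\gamma)|^2=k^n$. Since $\int V=0$,
$$\mathbb E\|TV\|_\infty\le2k^{n/2}\delta^3d\le\delta d.$$

Let $\tilde x$ be a conditionally independent copy of $x$ given $U_{8\delta}$, and let $\rho_0$ be the law of $x-\tilde x$. Then $\int\gamma\,d\rho_0=\eta_\gamma(8\delta)$ for $\gamma\in S$. Data processing gives
$$D(\rho_0\|\mathrm{Haar})\le I(x;\tilde x)\le I(x;U_{8\delta})\le2\delta d.$$

Apply the Gibbs inequality $\int\Phi\,d\rho_0\le\mathcal L(\Phi)+D(\rho_0\|\mathrm{Haar})$ to every translate of $TH$. This yields
$$\delta^2d\,\sup_G\operatorname{Re}(\omega TQ)\le3\mathcal L(TH)+6\delta d+\|TV\|_\infty.$$
The right side has expectation at most $20\delta d$. The supremum is nonnegative because $TQ$ has mean zero. Summing over $\omega\in\{\pm1,\pm i\}$ gives
$$\mathbb E\|TQ\|_\infty\le80/\delta.\tag{3.9}$$

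**A function that correlates with $TQ$.** Put $\theta=1/(2\sqrt k)$ and
$$u(\gamma)=\prod_{j=1}^n\sin(\theta\operatorname{Re}h_j(\gamma)).$$
This is an average of unimodular multiples of functions $e^{if}$, with $f$ real and $\|f\|_{B(\Gamma)}\le\theta kn=2048n$. Hence $\|u\|_{A(S)}\le N_E^*(2048n)$.

Fix $\gamma\ne0$ and write $Z=\operatorname{Re}h_j(\gamma)$. Then $\mathbb EZ^2\ge k/2$ and $\mathbb EZ^4\le3k^2$. The law of $h_j(\gamma)$ is invariant under conjugation, so
$$\mathbb E[h_j(\gamma)\sin\theta Z]=\mathbb E[Z\sin\theta Z]\ge\theta\,\mathbb EZ^2-\frac{\theta^3}6\mathbb EZ^4\ge\frac{3\sqrt k}{16}=3\cdot2^8.$$

By independence, (3.3) and (3.9),
$$\frac{2^{-7}3^n}{\delta}\le\mathbb E\sum_{\gamma\in S}\hat Q(\gamma)h(\gamma)u(\gamma)\le\mathbb E\big[\|u\|_{A(S)}\|TQ\|_\infty\big]\le\frac{80}\delta N_E^*(2048n).$$
Thus $N_E^*(2048n)\ge3^n/10240$ for every $n$.

For $t>0$, submultiplicativity gives $N_E^*(t)^{\lceil2048n/t\rceil}\ge3^n/10240$. Letting $n\to\infty$,
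$$N_E(t)\ge N_E^*(t)\ge3^{t/2048}\ge e^{t/2000}.\tag{3.10}$$

### 3.4. Operating functions are analytic

This last step follows the classical scheme of [6]. Let $F$ operate on $A(E)$. Since $E$ is infinite, $F(0)=0$. Recall that every finite subset of $\Gamma$ has a *local unit*: a real finitely supported function of $A(\Gamma)$-norm at most $2$ that equals $1$ on it.

**Local boundedness.** We claim that there are a finite $E_0\subset\Gamma$, a number $r\in(0,1]$ and $M<\infty$ with the following property. If $f$ is real, finitely supported, zero on $E_0$, and $\|f\|_{A(\Gamma)}\le r$, then $\|F\circ f\|_{A(E)}\le M$.

Otherwise, choose real finitely supported $f_n$ and local units $v_n$ inductively, so that:

- $\|f_n\|_{A(\Gamma)}\le2^{-n}$, and $f_n$ vanishes on the supports of $v_1,\dots,v_{n-1}$;
- $\|F\circ f_n\|_{A(E)}\ge n+\sum_{j<n}\|F\circ f_j\|_{A(E)}$;
- $v_n=1$ on the supports of $f_1,\dots,f_n$.

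For $f=\sum_nf_n$, we have $v_n\cdot(F\circ f)=\sum_{j\le n}F\circ f_j$. So $2\|F\circ f\|_{A(E)}\ge n$ for all $n$, which is impossible.

The set $E'=E\setminus E_0$ is not Sidon. Put $r'=r/(2+2|E_0|)$. Multiplying by a local unit and by $1-1_{E_0}$, we obtain
$$\|F\circ f\|_{A(S)}\le M\tag{3.11}$$
for every finite $S\subset E'$ and every real $f\in B(\Gamma)$ with $\|f\|\le r'$.

**Continuity.** Suppose $a_n\to a\in(-r',r')$ and $|F(a_n)-F(a)|\ge\varepsilon>0$. For finite sets $S'\subset S\subset E'$, apply (3.11) to $a+(a_n-a)1_{S'}$ with $n$ large. This gives
$$\|1_{S'}\|_{A(S)}\le C:=(M+|F(a)|)/\varepsilon.$$
Then $\sum_\gamma|\hat\Psi(\gamma)|\le4C\|\Psi\|_\infty$ for every polynomial $\Psi$ with spectrum in $E'$. This makes $E'$ a Sidon set, a contradiction. So $F$ is continuous on $(-r',r')$.

**Analyticity.** Put $\Phi(s)=F(\frac{r'}3\sin s)$. If $f\in B(\Gamma)$ is real with $\|f\|\le1$, then $\|\sin(f+s)\|\le e<3$ for every real $s$. By (3.11), $\|\Phi(f+s)\|_{A(S)}\le M$. Now
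$$\hat\Phi(n)e^{inf}=\frac1{2\pi}\int_0^{2\pi}\Phi(f+s)e^{-ins}\,ds,$$
so $|\hat\Phi(n)|\,N_{E'}^*(|n|)\le M$.

Applying (3.10) to $E'$ gives $|\hat\Phi(n)|\le Me^{-|n|/2000}$. Thus $\Phi$ is real-analytic, and $F$ is real-analytic near $0$. This proves Theorem 2. ∎

## References

1. J. Bourgain, *On the dichotomy problem for tensor algebras*, Trans. Amer. Math. Soc. 293 (1986), 793–798.
2. J. Bourgain and V. Milman, *Dichotomie du cotype pour les espaces invariants*, C. R. Acad. Sci. Paris Sér. I 300 (1985), 263–266.
3. F. I. Flores, *The convolution product is generally not an open map*, arXiv preprint, October 2026.
4. C. C. Graham and O. C. McGehee, *Essays in Commutative Harmonic Analysis*, Springer, 1979.
5. D. Guo, S. Shamai and S. Verdú, *Mutual information and minimum mean-square error in Gaussian channels*, IEEE Trans. Inform. Theory 51 (2005), 1261–1282.
6. H. Helson, J.-P. Kahane, Y. Katznelson and W. Rudin, *The functions which operate on Fourier transforms*, Acta Math. 102 (1959), 135–157.
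7. J.-P. Kahane and Y. Katznelson, *Contribution à deux problèmes concernant les fonctions de la classe A*, Israel J. Math. 1 (1963).
8. J.-P. Kahane and Y. Katznelson, *Entiers aléatoires, ensembles de Sidon, densité dans le groupe de Bohr et ensembles d'analyticité*, arXiv:0705.4261.
9. Y. Katznelson, *Sur les algèbres dont les éléments non négatifs admettent des racines carrées*, Ann. Sci. École Norm. Sup. 77 (1960), 167–174.
10. Y. Katznelson and P. Malliavin, *Vérification statistique de la conjecture de la dichotomie sur une classe d'algèbres de restriction*, C. R. Acad. Sci. Paris 262 (1966), 490–492.
11. P. Ohrysko, *Norm-controlled inversion in measure algebras*, arXiv:2609.27714.
12. M. Pawłowski, T. Paterek, D. Kaszlikowski, V. Scarani, A. Winter and M. Żukowski, *Information causality as a physical principle*, Nature 461 (2009), 1101–1104.
13. G. Pisier, *Arithmetic characterizations of Sidon sets*, Bull. Amer. Math. Soc. 8 (1983), 87–89. Proofs in *Conditions d'entropie et caractérisations arithmétiques des ensembles de Sidon*, Topics in Modern Harmonic Analysis, Rome, 1983, 911–944.
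14. W. Rudin, *Fourier Analysis on Groups*, Interscience, 1962.
15. N. Th. Varopoulos, *Tensor algebras and harmonic analysis*, Acta Math. 119 (1967), 51–112.
16. M. Zafran, *The dichotomy problem for homogeneous Banach algebras*, Ann. of Math. 108 (1978), 97–105.
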